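\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\matF}{\mathbb{F}_2}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dist}{dist}

\title{Mostow Rigidity for Cyclic Coverings of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Mostow rigidity holds for every infinite cyclic covering with finitely generated fundamental group of a finite-volume hyperbolic manifold of dimension $n\geq 4$. In particular, if such a manifold fibers over the circle with fiber $F$, the geometrically infinite manifold $F\times\matR$ has only one complete hyperbolic metric up to isometry. The result extends to all regular coverings whose fundamental group is non-trivial, finitely generated, and does not split over a virtually abelian subgroup. We also prove a converse for closed aspherical manifolds, which is a higher-dimensional analogue of Thurston's hyperbolization of mapping tori.
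\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Mostow and Prasad \cite{Mo,Pr}, a finite-volume hyperbolic manifold of dimension at least 3 is determined by its fundamental group. In infinite volume this is no longer true. If a hyperbolic 3-manifold fibers over the circle with fiber $\Sigma$, its infinite cyclic covering is just one of uncountably many hyperbolic structures on $\Sigma\times\matR$, which are classified by their end invariants \cite{BCM}.

In this article we study the same coverings in dimension $n\geq 4$. Let $M$ be a finite-volume hyperbolic $n$-manifold and let $\widetilde M$ be the covering associated with the kernel of a surjection $\pi_1(M)\to\matZ$. The manifold $\widetilde M$ has infinite volume and its limit set is the whole sphere, so it is geometrically infinite. Its fundamental group can nevertheless be finitely generated. This happens for the 4-manifolds of Battista -- Martelli \cite{BM}, for the fibered 5-manifolds of Italiano -- Martelli -- Migliorini \cite{IMM}, and for the fibered 7-manifolds of Guo \cite{Guo}. There are examples in every dimension: by \cite{BHW,Ag,Ki}, every closed arithmetic hyperbolic manifold of simplest type of dimension at least 3 has a finite covering that admits such a surjection.

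The problem of the rigidity of $\widetilde M$ was raised in \cite[Problem 29]{IMM}. Battista \cite{Ba} proved with a computer that one example in dimension 4 and one in dimension 5 are infinitesimally rigid, and conjectured that this is always the case. Other rigidity theorems in infinite volume are also local, like that of Kerckhoff -- Storm \cite{KS}, or assume that the two manifolds to be compared are already quasi-isometric, like that of Sullivan \cite{Su,Mc}. Here we solve the problem in its global form.

All hyperbolic manifolds are complete and connected. We say that a hyperbolic $n$-manifold $N$ is \emph{Mostow rigid} if every homotopy equivalence from $N$ to a hyperbolic $n$-manifold is homotopic to an isometry. Equivalently, every discrete and faithful representation $\pi_1(N)\to\Isom(\matH^n)$ is conjugate to the holonomy of $N$. Nothing is assumed about the ends, the cusps or the injectivity radius of the second manifold. Our main result is the following.

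\begin{teo}\label{main:teo}
Let $M$ be a finite-volume hyperbolic manifold of dimension $n\geq 4$. Every infinite cyclic covering of $M$ with finitely generated fundamental group is Mostow rigid.
\end{teo}

\begin{cor}\label{fiber:cor}
If $M$ is as above and fibers over the circle with fiber $F$, then $F\times\matR$ has exactly one complete hyperbolic metric up to isometry.
\end{cor}

So there is no analogue in higher dimension of the quasi-Fuchsian or singly degenerate structures on the product of a fiber with $\matR$. To our knowledge, no geometrically infinite manifold with finitely generated fundamental group was previously known to be Mostow rigid. Note that Theorem \ref{main:teo} concerns all discrete and faithful representations, while infinitesimal rigidity concerns nearby representations, discrete or not. Neither property formally implies the other, and we make no claim about the conjecture of \cite{Ba}.

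We say that a group \emph{splits} if it is a non-trivial amalgamated product or an HNN extension over a finitely generated virtually abelian subgroup, possibly trivial. Theorem \ref{main:teo} follows from a result in which the deck group is arbitrary.

\begin{teo}\label{normal:teo}
Let $\Gamma<\Isom(\matH^n)$ be a torsion-free lattice, with $n\geq 4$. Let $K$ be a non-trivial finitely generated normal subgroup of $\Gamma$ that does not split. Every discrete and faithful representation $K\to\Isom(\matH^n)$ is conjugate to the inclusion.
\end{teo}

Martelli \cite{Ma} asked whether Thurston's hyperbolization theorem for mapping tori \cite{Th} has a version in every dimension. The same methods give one for closed manifolds. The \emph{monodromy} of an infinite cyclic covering $\widetilde M$ is the element of $\Out(\pi_1(\widetilde M))$ induced by a generator of the deck group.

\begin{teo}\label{hyp:teo}
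Let $M$ be a closed aspherical smooth manifold of dimension $n\geq 4$. Let $\widetilde M$ be an infinite cyclic covering whose fundamental group is finitely generated and does not contain $\matZ^{n-2}$. The following are equivalent:
\begin{enumerate}
\item $M$ is homotopy equivalent to a closed hyperbolic manifold;
\item the monodromy has infinite order and $\widetilde M$ is homotopy equivalent to a hyperbolic $n$-manifold.
\end{enumerate}
\end{teo}

For instance, let $F$ be a closed aspherical smooth 4-manifold whose fundamental group does not contain $\matZ^3$. If $F\times\matR$ has any complete hyperbolic metric, then every diffeomorphism of infinite order in $\Out(\pi_1(F))$ has a mapping torus that is homotopy equivalent to a hyperbolic 5-manifold.

We now describe the proof of Theorem \ref{normal:teo}. As in \cite{Th}, we start from a compactness theorem. Given a representation $\rho$ of $K$, it allows us to assign a centre in $\matH^n$ to each of the representations $k\mapsto\rho(\gamma k\gamma^{-1})$ with $\gamma\in\Gamma$. The resulting map $\Gamma\to\matH^n$ is Lipschitz, and the preimages of unit balls have bounded cardinality: it is \emph{regular} in the sense of \cite{BST}. A regular map may fold, and need not be a quasi-isometry, so Sullivan's theorem does not apply. However, since source and target have the same volume growth, the map has a boundary extension in the critical Sobolev space $W^{1,n-1}$. This step is inspired by Bonk -- Saksman \cite{BS}. The zooming argument of Mostow and Sullivan shows that the extension is conformal almost everywhere. We exclude folds with a substitute for the covering theorem of Thurston and Canary \cite{Ca}, and we conclude with Hersch's eigenvalue argument \cite{He}, which was used in a similar way by Luckhaus -- Zemas \cite{LZ}.

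\subsection*{Structure of the paper}
In Section \ref{split:section} we show that the groups of Theorems \ref{main:teo} and \ref{hyp:teo} do not split, and we recall the compactness theorem.

In Section \ref{centre:section} we define the centre map and prove the covering lemma.

In Section \ref{boundary:section} we construct the boundary map, and in Section \ref{rigidity:section} we use it to prove Theorems \ref{main:teo} and \ref{normal:teo}.

In Section \ref{hyp:section} we prove Theorem \ref{hyp:teo}. Section \ref{questions:section} contains some consequences and questions.

\section{Splittings and Compactness}\label{split:section}

Throughout the paper $n\geq 4$, $d=n-1$ and $G=\Isom(\matH^n)$. We work in the ball model, with centre $o$ and sphere at infinity $S^d$. We write $\dist$ for the hyperbolic distance and $|\cdot|$ for the Euclidean norm. The round measure on $S^d$ is normalized to have mass 1.

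\subsection{Kleinian groups}
For us a \emph{Kleinian group} is a torsion-free discrete subgroup of $G$. We recall some standard facts, see \cite{Ra}. A Kleinian group is \emph{elementary} if it is virtually abelian. This holds if and only if it preserves a set of one or two points of $S^d$, and if and only if it contains no non-abelian free group. An elementary group is finitely generated, and all its non-trivial elements have the same fixed set in $S^d$, which consists of one or two points. Hence a non-elementary subgroup of a Kleinian group has trivial centralizer in that group. A non-trivial normal subgroup of a torsion-free lattice has limit set $S^d$, and in particular it is non-elementary.

\subsection{Cyclic coverings do not split}
The following proposition is where the hypothesis $n\geq4$ is needed.

\begin{prop}\label{nosplit:prop}
Let $M$ be an $n$-manifold and $\Gamma=\pi_1(M)$. Let $K$ be the kernel of a surjection $\Gamma\to\matZ$, and suppose that $K$ is finitely generated. Then $K$ does not split, provided that one of the following holds:
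\begin{enumerate}
\item $M$ is hyperbolic with finite volume;
\item $M$ is closed and aspherical, and $K$ does not contain $\matZ^{n-2}$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $K$ splits over $C$. The Bass -- Serre tree has edge set $K/C$. Fix a vertex $x$, and let $z(k)\in\matF[K/C]$ be the sum of the edges between $x$ and $kx$. Then $z$ is a cocycle. If it were a coboundary, the supports of the elements $z(k)$ would have bounded cardinality, and $K$ would have a bounded orbit in the tree. Hence $H^1(K;\matF[K/C])\neq0$.

Let $t\in\Gamma$ be an element that maps to $1\in\matZ$. The $\Gamma$-module $V=\matF[\Gamma/C]$ is the direct sum of the $K$-modules $V_j=t^j\,\matF[K/C]$ with $j\in\matZ$. Since $K$ is finitely generated, we have $H^1(K;V)=\bigoplus_jH^1(K;V_j)$. The element $t$ shifts these non-trivial summands, so $t-1$ is not surjective. The Wang exact sequence
\[
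H^1(K;V)\xrightarrow{\ t-1\ }H^1(K;V)\longrightarrow H^2(\Gamma;V)
\]
shows that $H^2(\Gamma;V)\neq0$.

Let $\overline M$ be the compact manifold obtained by truncating the cusps of $M$, if there are any. Let $W$ be the covering of $\overline M$ with fundamental group $C$. Poincar\'e -- Lefschetz duality gives
\[
H^2(\Gamma;V)\cong H_{n-2}(\overline M,\partial\overline M;V)=H_{n-2}(W,\partial W;\matF).
\]
We get a contradiction by showing that the last group vanishes. In case (2) the boundary of $W$ is empty, and $C$ has cohomological dimension smaller than $n-2$.

In case (1), suppose first that $C$ is trivial or generated by a loxodromic element. Then all the components of $\partial W$ are contractible. Since $n\geq4$, both $H_{n-2}(W;\matF)$ and $H_{n-3}(\partial W;\matF)$ vanish. Otherwise $C$ is parabolic. Then the inclusion of one component of $\partial W$ in $W$ is a homotopy equivalence, and the other components are contractible. So $H_j(\partial W;\matF)\to H_j(W;\matF)$ is an isomorphism for all $j\geq1$, and in particular for $j=n-2$ and $j=n-3$. In both situations we conclude with the exact sequence of the pair.
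\end{proof}

\subsection{Compactness}
Let $K$ be a torsion-free group with a finite generating set $S$. We denote by $\calD$ the set of discrete and faithful representations $K\to G$, with the topology of pointwise convergence. For $\sigma\in\calD$ and $y\in\matH^n$ we set
\[
|\sigma|_y=\max_{s\in S}\dist(y,\sigma(s)y).
\]
The next result is well known. We recall its proof because $K$ may not be finitely presented.

\begin{prop}\label{compact:prop}
Suppose that $K$ is not virtually abelian and does not split. There is a constant $L_0$ such that for every $\sigma\in\calD$ we have $|\sigma|_y\leq L_0$ for some $y\in\matH^n$.
\end{prop}
\begin{proof}
A group is \emph{small} if it contains no non-abelian free group. We may suppose $\calD\neq\varnothing$, so the small subgroups of $K$ are finitely generated and virtually abelian. If the statement fails, the theorem of Bestvina and Paulin \cite{Be,Pa} gives an isometric action of $K$ on an $\matR$-tree with small arc stabilizers and no global fixed point. There is no invariant line, since $K$ is not small. Guirardel \cite[Section 5]{Gu} proved that a finitely generated group with such an action splits over a small subgroup, provided that all its small subgroups are finitely generated. This is a contradiction.
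\end{proof}

\section{The Centre Map}\label{centre:section}

In this section we do not suppose that $\Gamma$ is a lattice. We only need the following hypothesis.
\begin{itemize}
\item[(H)] $\Gamma$ is a finitely generated torsion-free group, and $K$ is a finitely generated normal subgroup with trivial centralizer in $\Gamma$. The group $K$ is not virtually abelian and does not split.
\end{itemize}
It is satisfied by the groups of Theorem \ref{normal:teo}. We keep the notation $S$, $\calD$, $L_0$. For $\sigma\in\calD$ and $\gamma\in\Gamma$ we define $\sigma^\gamma\in\calD$ by
\[
\sigma^\gamma(k)=\sigma(\gamma k\gamma^{-1}).
\]
We have $(\sigma^\gamma)^\delta=\sigma^{\gamma\delta}$, and $\sigma^{k\gamma}=\sigma(k)\sigma^\gamma\sigma(k)^{-1}$ for $k\in K$.

\subsection{Consequences of the Margulis lemma}

\begin{lemma}\label{margulis:lemma}
For every $L>0$ there are constants $\varepsilon(L)>0$, $D(L)$ and $N(L)$ such that the following hold.
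\begin{enumerate}
\item If $\sigma\in\calD$ and $|\sigma|_y\leq L$, then $\dist(y,\sigma(k)y)\geq\varepsilon(L)$ for all $k\neq1$.
\item Every sequence $\sigma_i\in\calD$ with $|\sigma_i|_o\leq L$ has a subsequence that converges in $\calD$.
\item For every $\sigma\in\calD$, the set of points $y$ with $|\sigma|_y\leq L$ has diameter at most $D(L)$.
\item For every $\sigma\in\calD$ and $y\in\matH^n$, at most $N(L)$ elements $\gamma\in\Gamma$ satisfy $|\sigma^\gamma|_y\leq L$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, after conjugating we find $\sigma_i\in\calD$ and $k_i\neq1$ such that $|\sigma_i|_o\leq L$ and $\sigma_i(k_i)$ converges to an element of $O(n)$. Some positive power of this element is as close to the identity as we like. Hence for suitable $i$ and $j\geq1$ the non-trivial isometry $h=\sigma_i(k_i^j)$ moves every point of the closed ball $B(o,L)$ less than the Margulis constant. For each $s\in S$, the elements $h$ and $\sigma_i(s)^{-1}h\sigma_i(s)$ then generate an elementary group. So $\sigma_i(s)$ preserves the fixed set of $h$, and $\sigma_i(K)$ is elementary, a contradiction.

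In (2) a subsequence converges to a representation, which is discrete and faithful by (1).

The set in (3) is convex. If (3) fails, after conjugating we find a line $\ell$ through $o$ and $\sigma_i\in\calD$ such that $|\sigma_i|_y\leq L$ for all $y\in\ell\cap B(o,i)$. A limit $\sigma\in\calD$ satisfies $|\sigma|_y\leq L$ on the whole of $\ell$. So $\sigma(K)$ fixes the endpoints of $\ell$, a contradiction.

Finally, suppose that $|\sigma^\gamma|_y\leq L$ for some $\gamma$. Since $\sigma$ and $\sigma^\gamma$ have the same image, (1) and a volume count show that the number of $k\in K$ with $\dist(y,\sigma(k)y)\leq L$ is bounded in terms of $L$. An element $\gamma$ is determined by the map $s\mapsto\gamma s\gamma^{-1}$ on $S$, because $K$ has trivial centralizer. This proves (4).
\end{proof}

\subsection{The centre map}\label{centre:subsection}
Fix $\rho\in\calD$. For one element $\gamma$ in each coset of $K$, we use Proposition \ref{compact:prop} to choose a point $\Phi(\gamma)$ with $|\rho^\gamma|_{\Phi(\gamma)}\leq L_0$. We extend $\Phi$ equivariantly and obtain the \emph{centre map} $\Phi\colon\Gamma\to\matH^n$. It satisfies
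\begin{equation}\label{equiv:eqn}
|\rho^\gamma|_{\Phi(\gamma)}\leq L_0,\qquad \Phi(k\gamma)=\rho(k)\Phi(\gamma)\qquad\text{for all }\gamma\in\Gamma,\ k\in K.
\end{equation}

\begin{prop}\label{regular:prop}
The centre map has the following properties.
\begin{enumerate}
\item For every $\delta\in\Gamma$, the distance between $\Phi(\gamma)$ and $\Phi(\gamma\delta)$ is bounded independently of $\gamma$.
\item The preimage of every ball of radius 1 has at most $N(L_0+2)$ elements.
\end{enumerate}
\end{prop}
\begin{proof}
Let $l\geq 1$ be the maximal length in the generators $S$ of the elements $\delta s\delta^{-1}$ with $s\in S$. Since $\rho^{\gamma\delta}(s)=\rho^\gamma(\delta s\delta^{-1})$, we have $|\rho^{\gamma\delta}|_{\Phi(\gamma)}\leq lL_0$. By Lemma \ref{margulis:lemma}(3) the distance in (1) is at most $D(lL_0)$. If $\dist(y,\Phi(\gamma))\leq1$ then $|\rho^\gamma|_y\leq L_0+2$, so (2) follows from Lemma \ref{margulis:lemma}(4).
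\end{proof}

\subsection{The covering lemma}
It may happen a priori that $\Phi$ sends distant elements to nearby points. We show that this is impossible near a representation whose centres fill enough of $\matH^n$. For $\sigma\in\calD$ we set
\[
Z_L(\sigma)=\{\,y\in\matH^n\ :\ |\sigma^\gamma|_y\leq L\text{ for some }\gamma\in\Gamma\,\}.
\]

\begin{defn}
The representation $\sigma$ is \emph{full} if there is a constant $L$ with the following property: for any $m\geq1$ and any $h_1,\ldots,h_m\in G$, some point of $\matH^n$ lies in $h_jZ_L(\sigma)$ for at least $m/2$ indices $j$.
\end{defn}

This property is invariant under conjugation in $G$, and it holds if $Z_L(\sigma)=\matH^n$ for some $L$. The next proof uses geometric limits in the manner of J\o rgensen -- Marden \cite{JM}.

\begin{lemma}[Covering lemma]\label{covering:lemma}
Let $\sigma_i\in\calD$ converge to a full representation $\sigma\in\calD$. Let $\delta_i\in\Gamma$ be such that $|\sigma_i^{\delta_i}|_o$ is bounded. Then the sequence $\delta_i$ takes finitely many values.
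\end{lemma}
\begin{proof}
Suppose not. After passing to a subsequence, the elements $\delta_i$ are pairwise distinct and $\sigma_i^{\delta_i}$ converges to some $\sigma'\in\calD$. Let $H<G$ be the group of the limits of all convergent sequences $\sigma_i(k_i)$ with $k_i\in K$. It contains $\sigma(K)$ and $\sigma'(K)$.

We first show that $\sigma(K)$ has finite index in $H$. Let $h_1,\ldots,h_m\in H$ represent distinct left cosets of $\sigma(K)$, and write $h_j=\lim_i\sigma_i(k_{j,i})$. Since $\sigma$ is full, there are a point $y$, a set $J$ of at least $m/2$ indices, and elements $\gamma_j\in\Gamma$ such that $|h_j\sigma^{\gamma_j}h_j^{-1}|_y\leq L$ for $j\in J$. We have
\[
\sigma_i^{k_{j,i}\gamma_j}=\sigma_i(k_{j,i})\,\sigma_i^{\gamma_j}\,\sigma_i(k_{j,i})^{-1}\longrightarrow h_j\sigma^{\gamma_j}h_j^{-1}.
\]
Hence $|\sigma_i^{k_{j,i}\gamma_j}|_y\leq L+1$ for all $j\in J$ when $i$ is large. Suppose that $k_{j,i}\gamma_j=k_{j',i}\gamma_{j'}$ for infinitely many $i$. For these $i$ the element $k=k_{j,i}^{-1}k_{j',i}=\gamma_j\gamma_{j'}^{-1}$ of $K$ does not depend on $i$, so $h_j^{-1}h_{j'}=\sigma(k)$ and $j=j'$. Therefore the elements $k_{j,i}\gamma_j$ with $j\in J$ are distinct for large $i$. Lemma \ref{margulis:lemma}(4) gives $m\leq2N(L+1)$.

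It follows that $K$ has a finite index normal subgroup $K_0$ with $\sigma'(K_0)\subset\sigma(K)$. Take $k\in K_0$ and write $\sigma'(k)=\sigma(k')$. Then $\sigma_i\big((k')^{-1}\delta_ik\delta_i^{-1}\big)$ converges to the identity. By Lemma \ref{margulis:lemma}(1) we have $\delta_ik\delta_i^{-1}=k'$ for large $i$. Since $K_0$ is finitely generated, the element $\delta=\delta_j^{-1}\delta_i$ centralizes $K_0$ when $i$ and $j$ are large.

For every $k\in K$, the elements $k$ and $\delta k\delta^{-1}$ of $K$ then act in the same way on $K_0$ by conjugation. They are equal, because $\sigma(K_0)$ is non-elementary. So $\delta$ centralizes $K$ and is trivial. This contradicts the fact that the elements $\delta_i$ are distinct.
\end{proof}

\section{The Boundary Map}\label{boundary:section}

In this section and in the next one, $\Gamma$ and $K$ are as in Theorem \ref{normal:teo}. We fix $\rho\in\calD$ and its centre map $\Phi$, which we regard as a map to the unit ball of $\matR^n$. We denote by $W^{1,d}(S^d,S^d)$ the set of maps in $W^{1,d}(S^d,\matR^n)$ that take values in $S^d$ almost everywhere. Our goal is the following.

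\begin{prop}\label{boundary:prop}
There is a map $v\in W^{1,d}(S^d,S^d)$ such that $v\circ k=\rho(k)\circ v$ almost everywhere, for every $k\in K$.
\end{prop}

We obtain $v$ as a limit of maps defined on large spheres. For $\xi\in S^d$, let $x_r(\xi)$ be the point at distance $r$ from $o$ on the ray from $o$ to $\xi$. The letter $C$ denotes various constants, which may depend on $\Gamma$, $K$ and $\Phi$, but not on $r$, $t$ or $T$.

\subsection{The energy estimate}
We choose a $\Gamma$-invariant family of pairwise disjoint closed horoballs that do not contain $o$, one at each parabolic point. We call them the \emph{large horoballs}. Inside each of them we consider the \emph{small horoball} of the points at depth at least $\log4$. Let $X_0$ be the complement of the interiors of the small horoballs. The quotient $X_0/\Gamma$ is compact. If $\Gamma$ is cocompact, then $X_0=\matH^n$ and all the references to horoballs can be ignored.

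We pick a smooth compactly supported function $\psi\geq0$ on $\matH^n$ such that $\sum_\gamma\psi(\gamma^{-1}x)=1$ on a neighbourhood of $X_0$. On this neighbourhood we define the Euclidean convex combination
\[
u(x)=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}x)\,\Phi(\gamma).
\]
We measure $Du$ with the hyperbolic metric in the source and the Euclidean metric in the target.

\begin{lemma}\label{energy:lemma}
For all $T\geq1$ we have $\displaystyle\int_{X_0\cap B(o,T)}|Du|^d\leq CT$.
\end{lemma}
\begin{proof}
Set $w(\gamma)=e^{-\dist(o,\Phi(\gamma))}$. A hyperbolic ball of bounded radius centred at $\Phi(\gamma)$ has Euclidean diameter at most $Cw(\gamma)$. If $x\in X_0$ lies in the support of $\psi\circ\gamma^{-1}$, we write
\[
Du(x)=\sum_{\gamma'}D(\psi\circ\gamma'^{-1})(x)\,\big(\Phi(\gamma')-\Phi(\gamma)\big).
\]
Only the terms with $\gamma^{-1}\gamma'$ in a fixed finite set contribute. So $|Du(x)|\leq Cw(\gamma)$ by Proposition \ref{regular:prop}(1). The integral is therefore at most $C\sum_{\gamma\in E}w(\gamma)^d$, where $E$ is the set of elements with $\dist(o,\gamma o)\leq T+C$. This set has at most $Ce^{dT}$ elements.

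The ball $B(o,t)$ is covered by $Ce^{dt}$ balls of radius 1. By Proposition \ref{regular:prop}(2), at most $Ce^{dt}$ elements satisfy $w(\gamma)\geq e^{-t}$. Hence we can list the elements of $\Gamma$ as $\gamma_1,\gamma_2,\ldots$ with $w$ non-increasing, and then $w(\gamma_j)^d\leq C/j$. We deduce that
\[
\sum_{\gamma\in E}w(\gamma)^d\leq\sum_{j\leq\#E}\frac Cj\leq CT.\qedhere
\]
\end{proof}

Let $\Omega_r=x_r^{-1}(X_0)\subset S^d$. The map $x_r$ multiplies lengths by $\sinh r$, and the integral of the $d$-th power of the differential is invariant under scaling in dimension $d$. Writing the integral of Lemma \ref{energy:lemma} in polar coordinates, we find a sequence of radii $r\to\infty$ along which
\begin{equation}\label{slice:eqn}
\int_{\Omega_r}|D(u\circ x_r)|^d\leq C.
\end{equation}

\subsection{Filling the holes}
The complement of $\Omega_r$ is a finite union of open caps, which we call the \emph{holes}. Consider a small horoball with centre $p\in S^d$ at distance $b$ from $o$. The Busemann function at $p$ that vanishes at $o$ takes the value
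\[
\log\Big(e^{-r}+\tfrac12|\xi-p|^2\sinh r\Big)
\]
at the point $x_r(\xi)$. So the horoball produces a hole if and only if $b<r$, and the hole is the cap $|\xi-p|<s$, where
\begin{equation}\label{radius:eqn}
s^2=\frac{2(e^{-b}-e^{-r})}{\sinh r}\leq Ce^{-b-r}.
\end{equation}
Replacing $b$ with $b-\log4$ multiplies $s^2$ by at least 4. Hence $x_r$ sends the cap $|\xi-p|\leq2s$ into the large horoball. In particular the annuli $s\leq|\xi-p|\leq2s$ of the various holes are pairwise disjoint and contained in $\Omega_r$.

We extend $u\circ x_r$ from $\Omega_r$ to a Lipschitz map $u_r\colon S^d\to\matR^n$ as follows. When $r$ is large the caps are small, so in uniformly bi-Lipschitz coordinates a hole is the ball $|x|<s$ in $\matR^d$ and its annulus is $A=\{s\leq|x|\leq2s\}$. Let $\bar u$ be the mean of $u_r=u\circ x_r$ on $A$. We set $u_r(x)=\bar u$ for $|x|\leq s/2$, and
\[
u_r(x)=\bar u+\Big(\frac{2|x|}s-1\Big)\Big(u_r\Big(\frac{s^2x}{|x|^2}\Big)-\bar u\Big)\qquad\text{for }\frac s2\leq|x|\leq s.
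\]
These values lie in the convex hull of $u_r(A)$. By the Poincar\'e inequality on the annulus,
\[
\int_{|x|<s}|Du_r|^d\leq C\int_A\big(|Du_r|^d+s^{-d}|u_r-\bar u|^d\big)\leq C\int_A|Du_r|^d .
\]
Since the annuli are disjoint and $|u_r|\leq1$, the maps $u_r$ are bounded in $W^{1,d}$ along the sequence of (\ref{slice:eqn}). By Rellich's theorem a subsequence converges in measure to a map $v\in W^{1,d}(S^d,\matR^n)$.

\subsection{Equivariance}
\begin{proof}[Proof of Proposition \ref{boundary:prop}]
Fix $T>0$, and call a hole \emph{deep} if $b\leq r-T$. At most $Ce^{dt}$ small horoballs meet $B(o,t)$. Indeed, the point of such a horoball closest to $o$ is at bounded distance from $\Gamma o$, and a ball of fixed radius centred in $\Gamma o$ meets a bounded number of them. By (\ref{radius:eqn}) the deep holes have total measure at most
\[
C\sum_{0\leq j\leq r-T}e^{dj}e^{-d(j+r)/2}\leq Ce^{-dT/2}.
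\]
If a hole is not deep, then $s\leq Ce^{T/2}e^{-r}$. So $x_r$ sends the union of the hole and its annulus to a set of diameter at most $Ce^{T/2}$. We deduce that there is a constant $R$, which depends on $T$ but not on $r$, with the following property: if $\xi$ does not lie in a deep hole, then $u_r(\xi)$ is a convex combination of points $\Phi(\gamma)$ with $\dist(\gamma o,x_r(\xi))\leq R$.

Fix $k\in K$, and suppose that neither $\xi$ nor $k\xi$ lies in a deep hole. Pick $\gamma$ with $\dist(\gamma o,x_r(\xi))\leq R$. The rays from $ko$ and from $o$ to $k\xi$ are asymptotic, so
\[
\dist\big(kx_r(\xi),x_r(k\xi)\big)\leq\dist(ko,o).
\]
By Proposition \ref{regular:prop}(1), the points in the convex combination for $u_r(\xi)$ are at bounded hyperbolic distance from $\Phi(\gamma)$. Those in the combination for $u_r(k\xi)$ are at bounded hyperbolic distance from $\Phi(k\gamma)=\rho(k)\Phi(\gamma)$. The bounds depend only on $T$ and $k$. We have $\dist(o,\gamma o)\geq r-R$, and $\Phi$ is proper by Proposition \ref{regular:prop}(2). Therefore the three quantities
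\[
1-|\Phi(\gamma)|,\qquad|u_r(\xi)-\Phi(\gamma)|,\qquad|u_r(k\xi)-\rho(k)\Phi(\gamma)|
\]
tend to zero as $r\to\infty$, uniformly in such $\xi$.

The set of excluded points $\xi$ has measure that tends to zero as $T\to\infty$, uniformly in $r$. Since $\rho(k)$ is uniformly continuous on the closed ball, both $1-|u_r|$ and $u_r\circ k-\rho(k)\circ u_r$ tend to zero in measure. Hence $|v|=1$ and $v\circ k=\rho(k)\circ v$ almost everywhere.
\end{proof}

\section{The Proof of Rigidity}\label{rigidity:section}

We now prove that $v$ is a M\"obius transformation. We denote by $\iota\in\calD$ the inclusion of $K$ in $G$.

\subsection{Good points}
Choose $R_0$ such that the ball $B(o,R_0-1)$ projects onto more than half of the volume of $\matH^n/\Gamma$. We call $\xi\in S^d$ \emph{generic} if, for every unit speed ray $c$ that ends at $\xi$, the set of times $t$ with $\dist(c(t),\Gamma o)\leq R_0$ has lower density greater than $1/2$. The geodesic flow of $\matH^n/\Gamma$ is ergodic, and two rays with the same endpoint are eventually at distance less than 1 after a time shift. So almost every point is generic, by Birkhoff's theorem.

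\begin{lemma}\label{full:lemma}
The inclusion $\iota$ is full.
\end{lemma}
\begin{proof}
We have $\iota^\gamma=\gamma\iota\gamma^{-1}$. Hence $Z_L(\iota)$ contains the closed $R_0$-neighbourhood of $\Gamma o$ when $L=|\iota|_o+2R_0$. Given $h_1,\ldots,h_m\in G$, pick $\xi$ such that all the points $h_j^{-1}\xi$ are generic. Each set $h_jZ_L(\iota)$ contains $x_t(\xi)$ for a set of times of lower density greater than $1/2$. So at some time $x_t(\xi)$ lies in at least half of these sets.
\end{proof}

We fix a Borel representative $v\colon S^d\to S^d$. A Sobolev map is approximately differentiable almost everywhere, and its approximate differential equals its weak differential \cite[Section 6.1]{EG}. We call $\xi$ \emph{good} if it is generic, $v$ is approximately differentiable at $\xi$, and $Dv(\xi)\neq0$. The good points form the set $\{Dv\neq0\}$ up to a null set. This set has positive measure: otherwise $v$ would be almost everywhere constant, and $\rho(K)$ would fix a point of $S^d$.

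For $\xi\in S^d$ and $t\geq 0$, let $a_t^\xi\in G$ be the pure translation along the line through $o$ and $\xi$ that sends $o$ to $x_t(\xi)$. In the stereographic coordinates where $\xi=0$ and $-\xi=\infty$, it is the map $x\mapsto e^{-t}x$. Let $\xi$ be a good point and $\eta=v(\xi)$. We use these coordinates centred at $\xi$ in the source and at $\eta$ in the target. The approximate differentiability of $v$ then says that
\begin{equation}\label{zoom:eqn}
(a_t^\eta)^{-1}\circ v\circ a_t^\xi\longrightarrow A\quad\text{in measure as }t\to\infty,
\end{equation}
where $A\colon\matR^d\to\matR^d$ is the non-zero linear map that represents $Dv(\xi)$.

\subsection{Conformality}
The next lemma is an adaptation of a classical argument, see \cite[Chapter 2]{Mc}.

\begin{lemma}\label{zoom:lemma}
Let $\xi$ be a good point and $\eta=v(\xi)$. Then $A$ is a similarity. Moreover, let $t_i\to\infty$ and $\gamma_i\in\Gamma$ be such that $\dist(\gamma_io,x_{t_i}(\xi))\leq R_0$. Then a subsequence of
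\[
\sigma_i=(a_{t_i}^\eta)^{-1}\,\rho^{\gamma_i}\,a_{t_i}^\eta
\]
converges to a conjugate of $\iota$.
\end{lemma}
\begin{proof}
Sequences $t_i$ and $\gamma_i$ as in the statement exist because $\xi$ is generic. The elements $g_i=(a_{t_i}^\xi)^{-1}\gamma_i$ are bounded in $G$, so we may suppose that $g_i\to g$. By (\ref{zoom:eqn}) the maps $v_i=(a_{t_i}^\eta)^{-1}\circ v\circ\gamma_i$ converge in measure to $v_\infty=A\circ g$. We pass to a subsequence that converges almost everywhere. The equivariance of $v$ gives
\[
v_i\circ k=\sigma_i(k)\circ v_i\quad\text{almost everywhere, for all }k\in K.
\]

Since $A\neq0$, all the fibers of $v_\infty$ are null sets. So for each $k$ we can find three points $\zeta_1,\zeta_2,\zeta_3$ at which this identity holds for all $i$, such that both triples $\big(v_i(\zeta_j)\big)_j$ and $\big(v_i(k\zeta_j)\big)_j$ converge to triples of distinct points. The group $G$ acts properly on such triples, hence the sequence $\sigma_i(k)$ is bounded. After passing to a subsequence, $\sigma_i$ converges to a representation $\sigma$. It satisfies
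\begin{equation}\label{linear:eqn}
A\circ(gkg^{-1})=\sigma(k)\circ A
\end{equation}
almost everywhere, and thus by continuity wherever the left-hand side is defined.

Since $K$ is non-elementary, we can choose $k$ such that $h=gkg^{-1}$ does not fix $\infty$. Let $p=h^{-1}(\infty)$. The differential of $h$ at $x\neq p$ is a positive multiple of $OR_{x-p}$, where $O$ is a fixed orthogonal matrix and $R_z$ is the reflection in the hyperplane $z^\perp$. Consider the non-zero quadratic form $Q(x)=|Ax|^2$. We differentiate (\ref{linear:eqn}) and use that $\sigma(k)$ is conformal. We find that $Q\circ OR_z$ is a positive multiple of $Q$ for every $z\neq0$. The two forms have the same trace, so they are equal. Therefore $Q$ is invariant under all the products $R_zR_{z'}$, which generate $SO(d)$. This shows that $A$ is a similarity. Then $A\circ g$ is a M\"obius transformation, and it conjugates $\iota$ to $\sigma$ by (\ref{linear:eqn}).
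\end{proof}

\subsection{Injectivity}
A Sobolev map that is conformal almost everywhere can still have folds. We exclude them with the covering lemma.

\begin{lemma}\label{inj:lemma}
The map $v$ is injective on the set of good points.
\end{lemma}
\begin{proof}
Suppose that $\xi\neq\xi'$ are good points with $v(\xi)=v(\xi')=\eta$. Two sets of times of lower density greater than $1/2$ have unbounded intersection. So there are $t_i\to\infty$ and $\gamma_i,\gamma_i'\in\Gamma$ such that
\[
\dist(\gamma_io,x_{t_i}(\xi))\leq R_0,\qquad\dist(\gamma_i'o,x_{t_i}(\xi'))\leq R_0.
\]
Set $\delta_i=\gamma_i^{-1}\gamma_i'$. The two rays diverge, hence $\dist(o,\delta_io)\to\infty$. Define $\sigma_i$ as in Lemma \ref{zoom:lemma}, and note that
\[
\sigma_i^{\delta_i}=(a_{t_i}^\eta)^{-1}\,\rho^{\gamma_i'}\,a_{t_i}^\eta.
\]
We apply Lemma \ref{zoom:lemma} to $\xi$ and then to $\xi'$. Along a subsequence, both $\sigma_i$ and $\sigma_i^{\delta_i}$ converge to conjugates of $\iota$. These are full by Lemma \ref{full:lemma}, so we contradict Lemma \ref{covering:lemma}.
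\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{normal:teo}]
We first normalize $v$. Fix a good point. The limit in (\ref{zoom:eqn}) is a M\"obius transformation, so for large $t$ the map on the left of (\ref{zoom:eqn}) pushes the round measure to a probability measure $\nu$ with no atom of mass at least $1/2$.

Let $\beta_\zeta$ be the Busemann function at $\zeta$ that vanishes at $o$. The function $y\mapsto\int\beta_\zeta(y)\,d\nu(\zeta)$ is convex, and its asymptotic slope along the ray to a point $\zeta_0$ is $1-2\nu(\{\zeta_0\})>0$. Hence it has a minimum, which we move to $o$ with an element of $G$. After this, the vanishing of the gradient at $o$ says that $\int\zeta\,d\nu(\zeta)=0$. So there are $g_1,g_2\in G$ such that $f=g_1\circ v\circ g_2$ satisfies
\[
\int_{S^d}f=0\in\matR^n.
\]

The map $f$ lies in $W^{1,d}(S^d,S^d)$. Let $J$ be the absolute value of its Jacobian. By Lemma \ref{zoom:lemma} the differential $Df$ is almost everywhere zero or conformal, so its Hilbert -- Schmidt norm satisfies $|Df|^2=d\,J^{2/d}$. By Lemma \ref{inj:lemma} the map $f$ is injective on a set $E$ of points of approximate differentiability, and $J=0$ almost everywhere outside $E$. The set $E$ is a countable union of measurable sets on which $f$ is Lipschitz \cite[3.1.8]{Fe}. The area formula therefore gives $\int J\leq1$.

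The first non-zero eigenvalue of the Laplacian on $S^d$ is $d$. Since $f$ has mean zero and $2/d\leq1$, we get
\[
d=d\int|f|^2\leq\int|Df|^2=d\int J^{2/d}\leq d\Big(\int J\Big)^{2/d}\leq d.
\]
All these inequalities are then equalities, and the components of $f$ lie in the first eigenspace. This means that $f$ agrees almost everywhere with a linear map of $\matR^n$. The linear map is orthogonal because $|f|=1$. Hence $v$ agrees almost everywhere with some $g\in G$, and by equivariance $\rho(k)=gkg^{-1}$ for all $k\in K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:teo} and Corollary \ref{fiber:cor}]
The fundamental group $K$ of the covering is a normal subgroup of the lattice $\pi_1(M)$. It is non-trivial, and it does not split by Proposition \ref{nosplit:prop}. A homotopy equivalence to a hyperbolic $n$-manifold gives a discrete and faithful representation of $K$. By Theorem \ref{normal:teo} some isometry induces the same isomorphism of fundamental groups, up to conjugation. The two maps are homotopic since the manifolds are aspherical. For the corollary, note that $F\times\matR$ is an infinite cyclic covering of $M$ and that $F$ is a compact manifold or the interior of one.
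\end{proof}

\section{Hyperbolization}\label{hyp:section}

In this section $\Gamma$ is not known to be a lattice, so we replace the analysis at infinity with a degree argument. We prove the following.

\begin{teo}\label{extension:teo}
Let $M$ be a closed aspherical smooth $n$-manifold. Suppose that $\Gamma=\pi_1(M)$ and $K$ satisfy \textup{(H)}, and that $K$ has a discrete and faithful representation in $G$. Then $\Gamma$ is isomorphic to a cocompact lattice in $G$.
\end{teo}

\subsection{Adapted maps}
Let $X$ be the universal covering of $M$, with a triangulation lifted from $M$ and a base vertex $x_0$. We measure distances between vertices and between simplices of $X$ by counting edges. The space $X$ is \emph{uniformly contractible}: every subset of bounded diameter contracts inside a neighbourhood whose radius depends only on that diameter. We also fix a cocompact lattice $\Lambda<G$ and a $\Lambda$-invariant triangulation $\calT$ of $\matH^n$.

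A simplicial map $\phi\colon X\to\calT$ is \emph{$L$-adapted} to $\rho\in\calD$ if
\[
|\rho^\gamma|_{\phi(\gamma x_0)}\leq L\qquad\text{for all }\gamma\in\Gamma.
\]
Such a map exists for some $L$, after subdividing the triangulation of $M$. To construct it, send each vertex of $X$ to $\Phi(\gamma)$, where $\gamma x_0$ is a closest point in the orbit of $x_0$, and extend with straight simplices. This map is Lipschitz by Proposition \ref{regular:prop}(1). The cover of $\matH^n$ by the open stars of $\calT$ has a positive Lebesgue number, so after finitely many barycentric subdivisions the map has a simplicial approximation $\phi$. The points $\phi(\gamma x_0)$ and $\Phi(\gamma)$ are at bounded distance, so $\phi$ is adapted by (\ref{equiv:eqn}).

Let $\phi$ be any $L$-adapted map. By Lemma \ref{margulis:lemma}(4) there is a constant $N$ such that each vertex of $\calT$ is the image of at most $N$ vertices of $X$. In particular $\phi$ is proper. Its degree modulo 2 is the parity of the number of $n$-simplices mapped onto any given $n$-simplex of $\calT$. If the degree is odd then $\phi$ is surjective, so $Z_{L'}(\rho)=\matH^n$ for some $L'$ and $\rho$ is full.

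\subsection{The degree is odd}
The first lemma is a large-scale relative of the results of Bonk -- Kleiner \cite{BK} on maps of bounded multiplicity.

\begin{lemma}\label{cluster:lemma}
Let $\phi$ be an adapted map. For every integer $R\geq3$ there are an $n$-simplex $\tau_R$ of $\calT$ and a set $A_R$ of $n$-simplices mapped onto $\tau_R$ with the following properties: the cardinality of $A_R$ is odd, and every other $n$-simplex mapped onto $\tau_R$ is at distance greater than $R-2$ from the elements of $A_R$.
\end{lemma}
\begin{proof}
On the vertices of $X$, consider the equivalence relation generated by the pairs of vertices that have the same image under $\phi$ and are at distance at most $R$. Every class has at most $N$ elements, and hence diameter at most $NR$. Let $Y$ be the simplicial complex whose vertices are the classes and whose simplices are the images of the simplices of $X$. It is locally finite and has dimension at most $n$. The map $\phi$ factors as $\bar\phi\circ q$, where $q\colon X\to Y$ is the quotient map. Two adjacent vertices with the same image under $\phi$ are equivalent, so $\bar\phi$ is injective on each simplex.

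We choose a representative in each class. Since $X$ is uniformly contractible, this choice extends skeleton by skeleton to a map $q'\colon Y\to X$ that sends simplices to sets of uniformly bounded diameter. The map $q'\circ q$ is at bounded distance from the identity. Again by uniform contractibility, it is properly homotopic to the identity. Thus $q$ and $q'$ are proper, and $q$ is injective on locally finite homology with coefficients in $\matF$. In particular the image of the fundamental cycle of $X$ is not zero.

So there is an $n$-simplex $\theta$ of $Y$ such that the set $A_R$ of $n$-simplices mapped onto $\theta$ by $q$ has odd cardinality. We set $\tau_R=\bar\phi(\theta)$. Suppose that an $n$-simplex is mapped onto $\tau_R$ and is at distance at most $R-2$ from an element of $A_R$. Then the corresponding vertices of the two simplices are at distance at most $R$, so they are equivalent. Hence this simplex also belongs to $A_R$.
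\end{proof}

\begin{lemma}\label{degree:lemma}
Every adapted map has odd degree. In particular every $\rho\in\calD$ is full.
\end{lemma}
\begin{proof}
Let $\phi$ be $L$-adapted to $\rho$. We apply Lemma \ref{cluster:lemma} with $R\to\infty$, and we pass to subsequences freely. The sets $A_R$ have bounded cardinality. We may suppose that their cardinality is constant and, after enumerating them, that the distance between any two of their elements is either bounded or divergent. This partitions $A_R$ into clusters, one of which has odd cardinality. We replace $A_R$ with this cluster. Now $A_R$ has bounded diameter, and its distance from the other $n$-simplices mapped onto $\tau_R$ tends to infinity.

By cocompactness we may suppose that there are $\gamma_R\in\Gamma$ and $\lambda_R\in\Lambda$ such that $A=\gamma_R^{-1}A_R$ and $\tau=\lambda_R^{-1}\tau_R$ do not depend on $R$. The map $\phi_R=\lambda_R^{-1}\circ\phi\circ\gamma_R$ is $L$-adapted to $\rho_R=\lambda_R^{-1}\rho^{\gamma_R}\lambda_R$, and it sends the simplices of $A$ onto $\tau$. Each vertex of $X$ has therefore finitely many possible images under these maps. So we may suppose that $\phi_R$ is eventually equal on each simplex to a simplicial map $\phi_\infty$. By Lemma \ref{margulis:lemma}(2) we may also suppose that $\rho_R$ converges to some $\sigma\in\calD$.

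The map $\phi_\infty$ is $L$-adapted to $\sigma$, and the $n$-simplices that it maps onto $\tau$ are exactly those of $A$. Hence $\phi_\infty$ has odd degree and $\sigma$ is full.

Suppose that for infinitely many $R$ the map $\phi_R$ sends some $n$-simplex $\Delta_R\notin A$ onto $\tau$. Then $\Delta_R$ leaves every compact set. Choose $\delta_R\in\Gamma$ with $\delta_Rx_0$ at bounded distance from $\Delta_R$. The points $\phi_R(\delta_Rx_0)$ are bounded, so $|\rho_R^{\delta_R}|_o$ is bounded. This contradicts Lemma \ref{covering:lemma}. Therefore $\phi_R$ has odd degree for large $R$, and so does $\phi$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{extension:teo}]
Take $\rho\in\calD$ and its centre map $\Phi$. It is Lipschitz for a word metric on $\Gamma$ by Proposition \ref{regular:prop}(1). Every point of $\matH^n$ is at bounded distance from its image, because the simplicial approximation is surjective by Lemma \ref{degree:lemma}.

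We claim that a bound on $\dist(\Phi(\gamma),\Phi(\gamma\delta))$ confines $\delta$ to a finite set that does not depend on $\gamma$. If not, there are $\gamma_i\in\Gamma$ and pairwise distinct $\delta_i\in\Gamma$ with $\dist(\Phi(\gamma_i),\Phi(\gamma_i\delta_i))$ bounded. Pick $g_i\in G$ with $g_io=\Phi(\gamma_i)$ and set $\sigma_i=g_i^{-1}\rho^{\gamma_i}g_i$. Both $|\sigma_i|_o$ and $|\sigma_i^{\delta_i}|_o$ are bounded. A subsequence of $\sigma_i$ converges in $\calD$, and its limit is full by Lemma \ref{degree:lemma}. This contradicts Lemma \ref{covering:lemma}.

So $\Phi$ is a coarse equivalence. Since $\matH^n$ and the Cayley graph of $\Gamma$ are geodesic spaces, it is a quasi-isometry. By a theorem of Tukia \cite{Tu}, see also \cite[Chapter 23]{DK}, a finitely generated group quasi-isometric to $\matH^n$ with $n\geq3$ acts properly and cocompactly on $\matH^n$ by isometries. The action is faithful because $\Gamma$ is torsion-free.
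\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp:teo}]
Let $\Gamma=\pi_1(M)$ and $K=\pi_1(\widetilde M)$. If (1) holds, then $\Gamma$ is a cocompact lattice in $G$ and $\widetilde M$ is homotopy equivalent to $\matH^n/K$. The centralizer of $K$ in $\Gamma$ is trivial, so the monodromy has infinite order.

Suppose that (2) holds. The group $K$ is isomorphic to a Kleinian group, and it has cohomological dimension at least $n-1$ because $\Gamma/K=\matZ$. Since it does not contain $\matZ^{n-2}$, it is not virtually abelian, and so it has trivial centre. An element of $\Gamma$ that centralizes $K$ lies in $K$, since the monodromy has infinite order. Hence $K$ has trivial centralizer. Finally, $K$ does not split by Proposition \ref{nosplit:prop}. So (H) holds, and Theorem \ref{extension:teo} implies (1) because $M$ is aspherical.
\end{proof}

\section{Further Remarks and Open Questions}\label{questions:section}

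\subsection{Two consequences}
Let $K$ and $\Gamma$ be as in Theorem \ref{normal:teo}. The group $K$ has no discrete and faithful representation in $\Isom(\matH^m)$ with $m<n$. Indeed, such a representation would give one in $G$ whose limit set is not the whole sphere. Moreover, every automorphism of $K$ is induced by a unique element of the normalizer of $K$ in $G$. This normalizer is discrete and contains the lattice $\Gamma$. Hence $\Out(K)$ is isomorphic to $\Isom(\matH^n/K)$ and contains $\Gamma/K$ with finite index.

\subsection{The hypotheses}
Theorem \ref{main:teo} is false for $n=3$, as we recalled in the introduction. It also fails in general if we allow representations in $\Isom(\matH^{n+1})$. If $M$ is closed and contains a two-sided embedded totally geodesic hypersurface, a small bending \cite{JoM} gives a discrete and faithful representation of $\Gamma$ whose limit set is not a round sphere, and its restriction to $K$ has the same limit set.

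The splitting hypothesis in Theorem \ref{normal:teo} is related to a well-known problem \cite{Re}. If a closed hyperbolic 4-manifold were a surface bundle over a surface, the group of the fiber would be a finitely generated normal subgroup that is not Mostow rigid.

\subsection{Questions}
We used the finite generation of $K$ in both Propositions \ref{nosplit:prop} and \ref{compact:prop}, and we do not know whether Theorem \ref{main:teo} needs it.

\begin{quest}
Is every infinite cyclic covering of a finite-volume hyperbolic manifold of dimension at least 4 Mostow rigid?
\end{quest}

Theorem \ref{hyp:teo} is limited to closed manifolds, while the fibered examples of \cite{IMM,Guo} have cusps.

\begin{quest}
Does Theorem \ref{extension:teo} extend to compact aspherical manifolds whose boundary components are flat and $\pi_1$-injective, with a finite-volume lattice in the conclusion?
\end{quest}

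\end{document}
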